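# On the blowup mechanism of smooth solutions to a 2D genuinely nonlinear hyperbolic system with large initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the first singularities of smooth solutions to the 2D system $\partial_t\rho+\operatorname{div}U=0$, $\partial_tU+\nabla\log\rho=0$. The data may be arbitrarily large. We assume no symmetry, no nondegeneracy and no closeness to a known solution, only that a magnetic geodesic flow defined by the data has no trapped orbit. If the lifespan $T$ is finite, then the solution stays bounded, its gradient grows exactly like $(T-t)^{-1}$, and every singularity consists of finitely many forming shocks with distinct directions. More precisely, $\rho$ is locally a regular function of the space-time variables and of finitely many eikonal functions. The proof rests on a compactness theorem for holomorphic discs attached to the backward light cones.

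## 1. Introduction

This paper studies the breakdown of smooth solutions to

$$\partial_t\rho+\operatorname{div}U=0,\qquad \partial_tU+\nabla\log\rho=0,\qquad z=x+iy\in\mathbb R^2,\quad \rho>0. \tag{1.1}$$

The system is symmetrizable and strictly hyperbolic, and its two nonzero speeds $\pm\rho^{-1/2}$ are genuinely nonlinear. For $\varphi=\log\rho$ it becomes

$$\partial_t^2e^{\varphi}=\Delta\varphi,\qquad (\varphi,\partial_t\varphi)|_{t=0}=(\varphi_0,\varphi_1). \tag{1.2}$$

Throughout, $\nabla\varphi_0,\varphi_1\in C_c^\infty(\mathbb R^2)$. Equation (1.2) is also known as the hyperbolic geometric flow on surfaces [11], and as the Boyer–Finley or dispersionless 2D Toda equation. By the local theory [16], it has a unique smooth solution on a maximal interval $[0,T)$. If $T<\infty$, then $\|\varphi(t)\|_{L^\infty}+\|\partial_{t,z}\varphi(t)\|_{L^\infty}$ is unbounded.

### 1.1. Reviews and problems

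Alinhac [1] distinguishes two mechanisms of breakdown. In one, the solution itself becomes infinite. In the other, called geometric blowup, the solution is regular in coordinates adapted to the characteristics and only the change of coordinates degenerates. Li, Xu and Yin [13] construct a class of large data with geometric blowup for 1D $n\times n$ systems. They ask whether the solution itself can blow up, and they propose the extension to several space dimensions.

In several dimensions, geometric blowup has been established for small data [2, 5], including small nondegenerate data for (1.2) [6]. It is also known near plane waves [14], near a self-similar Burgers profile [4], and for short pulses [7]. Klainerman, Wang, Yang and Yu [10] prove breakdown for all small compactly supported irrotational disturbances of a 3D gas. In each of these works the solution stays close to an explicit model.

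Away from such models other things happen. Compressible flows can implode [19], and Majda's conjecture on linearly degenerate systems fails in 3D [22]. Since the conserved energy is supercritical, it gives little information about a singularity. Two problems therefore arise for (1.1).

**Q1.** For which large data does the solution stay bounded up to the blowup time?

**Q2.** For such data, is every first singularity a geometric blowup, and what is its rate?

To our knowledge, Q2 has not been answered outside perturbative or symmetric settings for any genuinely nonlinear multidimensional wave equation.

### 1.2. Statement of main results

A *magnetic geodesic* is a unit speed curve of the metric $e^{\varphi_0}|dz|^2$ whose geodesic curvature, measured with the left normal, equals $-\varphi_1/2$. The data are *nontrapping* if every magnetic geodesic leaves every compact set, both forward and backward.

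A *light ray* is a null geodesic of $-dt^2+e^\varphi|dz|^2$. For $P=(t,z)$, consider the light ray arriving at $P$ in the direction $(-\sin\omega,\cos\omega)$, and set

$$\mu(P,\omega)=\exp\Big(\frac12\int_0^t\partial_t\varphi\,dt'\Big), \tag{1.3}$$

where the integral is taken along the ray. This is the factor by which characteristic surfaces around the ray have been compressed.

**Theorem 1.1.** *Let the data be nontrapping and let $T<\infty$. There are constants $c,C>0$ such that the following hold on $[0,T)\times\mathbb R^2$.*

1. *$|\varphi|\le C$, $\ \partial_t\varphi\le C$, and $|\nabla\varphi|\le C(1+|\partial_t\varphi|)$.*

2. *The gradient and the compression factor satisfy*
$$\frac c{T-t}\le\|\partial_{t,z}\varphi(t)\|_{L^\infty}\le\frac C{T-t},\qquad c(T-t)\le\inf_{z,\omega}\mu\le C(T-t).$$

3. *For every $N\ge1$, the set $[0,T)\times\mathbb R^2$ has a finite cover by relatively open sets with the following property. On each of them there are an integer $k\ge0$ and bounded smooth functions $R=(R_1,\dots,R_k)$ such that*
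$$\varphi=\Phi(t,z,R),\qquad \nu_j\,dR_j=dt-e^{\varphi/2}(-\sin\omega_j\,dx+\cos\omega_j\,dy). \tag{1.4}$$
*Here $\Phi,\nu_j,\omega_j$ are functions of $(t,z,R)$ with bounded derivatives up to order $N$. The directions $\omega_j$ are uniformly separated modulo $2\pi$. The derivatives $\partial_{R_j}\Phi$ are uniformly negative, and $\nu_j$ is comparable to $\mu(P,\omega_j)$.*

**Remark 1.1.** By (1.4), each $R_j$ solves the eikonal equation $e^\varphi(\partial_tR_j)^2=|\nabla R_j|^2$. If $k=1$ and $\cos\omega_1$ stays away from zero, solve (1.4) for $dy$. Then $y$ and $\varphi$ have bounded derivatives up to order $N$ in the coordinates $(t,x,R_1)$, and $|\partial_{R_1}y|$ is comparable to $\nu_1$. This is Alinhac's geometric blowup. The case $k\ge2$ describes several shocks forming at one point. Degenerate shocks of finite or infinite order are included.

**Remark 1.2.** Nontrapping holds whenever

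$$|z|\big(|\nabla\varphi_0|+e^{\varphi_0/2}|\varphi_1|\big)<2\quad\text{on }\mathbb R^2. \tag{1.5}$$

Indeed, the Euclidean curvature of a magnetic geodesic is at most half the expression in brackets, so $|z|^2$ is uniformly convex in Euclidean arclength. Condition (1.5) is scale invariant. It allows arbitrarily large oscillation of $\varphi_0$ and does not restrict higher derivatives.

**Remark 1.3.** By part 1, $\int_0^T|\partial_{t,z}\varphi(t,z)|\,dt$ is bounded uniformly in $z$. Hence $U-U|_{t=0}$ is bounded too.

**Remark 1.4.** With trapping, $\varphi$ itself can blow up. The solution $e^\varphi=4(1-t^2)(1+|z|^2)^{-2}$, although not constant at infinity, illustrates this: the unit circle is a closed magnetic geodesic. We do not classify the singularities of trapping data. Our proof also uses the integrability of (1.2), and we make no claim for other pressure laws.

### 1.3. Comments on the proof of Theorem 1.1

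Ward [21] showed that solutions of (1.2) define Einstein–Weyl spaces. Points of such spaces correspond to holomorphic curves, by Hitchin [9]. LeBrun and Mason [12] use holomorphic discs to describe the globally smooth, conformally compact Lorentzian ones. The degenerate complex structure used below is of the kind studied by Bohr and Paternain [3]. Manakov and Santini [17] derived implicit solutions and wave breaking for (1.2) by an inverse spectral method. We take the correspondence between points and discs from this literature. Our contribution is to control the discs at an arbitrary first singularity.

- The backward causal geodesics from $P$ form a holomorphic disc in a space built from the initial data alone. The value $\varphi(P)$ is read off from its derivative at the centre.
- A maximum principle excludes bubbling in the sense of Gromov [8]. So the discs form a precompact family up to time $T$.
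- A limit disc can branch only at its boundary, and only simply. The last fact uses that $T$ is the *first* singular time.
- Each branch point supplies one eikonal function.

Section 2 constructs the discs, Section 3 proves compactness, Section 4 studies the branch points, and Section 5 completes the proof.

We use standard elliptic estimates and the Carleman similarity principle [18, §2.3]. The latter says that a solution of $|\bar\partial u|\le C|u|$ is locally a continuous invertible matrix times a holomorphic function. In particular it vanishes to finite order or identically, and Hurwitz's theorem holds for scalar solutions with a common constant $C$.

## 2. Reduction

Put $q=e^{\varphi/2}$, $b=\varphi_t/2$ and $\chi=(\varphi_xdy-\varphi_ydx)/2$. Introduce a complex angle $w=\theta+i\sigma$ with $\sigma\ge0$, and let $\lambda=e^{iw}\in\overline{\mathbb D}$. Define

$$e^1=q(\cos w\,dx+\sin w\,dy),\qquad e^2=q(-\sin w\,dx+\cos w\,dy),$$
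$$\eta=e^2-dt,\qquad \vartheta=dw+\chi+be^1,\qquad \Omega=\vartheta\wedge\eta .$$

Write $e^j_\theta$ for the real forms obtained at $\sigma=0$. Then

$$e^1=\cosh\sigma\,e^1_\theta+i\sinh\sigma\,e^2_\theta,\qquad e^2=\cosh\sigma\,e^2_\theta-i\sinh\sigma\,e^1_\theta,$$
$$de^1=(dw+\chi)\wedge e^2+b\,dt\wedge e^1,\qquad de^2=-(dw+\chi)\wedge e^1+b\,dt\wedge e^2. \tag{2.1}$$

Equation (1.2) says that the real form $\frac12\rho_t\,dx\wedge dy+dt\wedge\chi$ is closed. Write it as $da$. By (2.1),

$$\Omega=d\alpha,\qquad \alpha=e^1+a+t\,dw .$$

Let $X$ be the real vector field with $dt(X)=1$ and $\eta(X)=\vartheta(X)=0$. Its orbits solve

$$\dot z=\frac{2i\lambda}{q(1+|\lambda|^2)},\qquad \dot\lambda=\lambda\Big(b\,\frac{1-|\lambda|^2}{1+|\lambda|^2}-i\chi(\dot z)\Big). \tag{2.2}$$

This system is smooth for $|\lambda|\le1$. The orbits with $|\lambda|=1$ are the light rays, and the others are timelike. The flow preserves $\Omega$, and hence also the span of $\eta$ and $\vartheta$.

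Let $Z=\mathbb R^2\times\overline{\mathbb D}$ be the slice $t=0$. On $Z$ the forms

$$\hat\eta=\frac{2i\lambda}{q}\eta=dz-\lambda^2d\bar z,\qquad \hat\vartheta=i\lambda\vartheta=d\lambda+i\lambda\chi+\frac{ibq}2(dz+\lambda^2d\bar z)$$

are smooth. They are the $(1,0)$-forms of a complex structure on $\{|\lambda|<1\}$, which degenerates at $|\lambda|=1$. On $|\lambda|=1$, the curves $\eta=\vartheta=0$, $e^1>0$ are the magnetic geodesics. Differentiation on $Z$ gives

$$d\eta=-\vartheta\wedge e^1,\qquad d\vartheta=-K\,e^1\wedge\eta+b\,\vartheta\wedge\eta, \tag{2.3}$$

where $K$ is smooth for $\lambda\ne0$ and $K=O(1/|\lambda|)$. Thus normal variations of magnetic geodesics solve the Jacobi equation $n''+Kn=0$.

For $P=(t,z)$ with $0<t<T$ and $\zeta=e^{i\omega}\in\overline{\mathbb D}$, follow the orbit through $(P,\lambda=\zeta)$ back to time $0$. This defines a smooth map

$$\Psi_P:\overline{\mathbb D}\to Z .$$

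We use the same letters for forms and their pullbacks. Over $P$ we have $\eta=0$ and $\vartheta=d\omega$. Hence on the disc $\hat\eta=A\,d\zeta$ and $\hat\vartheta=B\,d\zeta$ for some functions $A,B$. In other words, $\Psi_P$ is holomorphic. Put $\|d\Psi_P\|^2=|A|^2+|B|^2$.

By (2.2), $\lambda/\zeta$ is smooth and has no zero, and

$$\Psi_P(0)=(z,0),\qquad \partial_\zeta\lambda(0)=e^{(\varphi_0(z)-\varphi(P))/2}. \tag{2.4}$$

The projection of $\Psi_P(\partial\mathbb D)$ to $\mathbb R^2$ is the *wave front* $\Gamma_P$. Below, $ds$ and $\kappa$ denote arclength and geodesic curvature for $e^{\varphi_0}|dz|^2$.

**Lemma 2.1.** *The curve $\Gamma_P$ is immersed, and along it*

$$\eta=0,\qquad \vartheta=(\kappa+b)\,ds=\mu\,d\omega. \tag{2.5}$$

*For $t\ge T/2$ one has $0<\kappa+b\le C$. A displacement $\delta P$ moves $\Gamma_P$ along its left normal by $\eta_{P,\omega}(\delta P)/\mu$. Moreover, $\zeta\mapsto z$ is an orientation-preserving local diffeomorphism on $\mathbb D$.*

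*Proof.* Along a light ray, (2.1) gives $L_X\eta=b\eta$. This proves the displacement formula. It also gives $\eta(J)=0$ for the variation field $J=\partial_\omega$.

Since $\iota_J\Omega=\vartheta(J)\eta$ is invariant, at time $t'$ we have $\vartheta(J)=\mu_{t'}:=\exp\int_{t'}^tb$. By (2.1), $Y=e^1(J)$ satisfies $\dot Y=-\mu_{t'}+2bY$ and $Y(t)=0$. Therefore

$$Y(0)=\mu^{-2}\int_0^t\mu_{t'}^3\,dt'>0 .$$

So $\Gamma_P$ is immersed, (2.5) holds, and $\kappa+b=\mu^3/\int_0^t\mu_{t'}^3dt'$. This is bounded for $t\ge T/2$, because $\mu_{t'}\ge c\mu$ when $t'\le T/2$.

In $\mathbb D$, the identity $d\hat\eta=-2\lambda\,d\lambda\wedge d\bar z$ gives $|\bar\partial A|\le C|A|$ locally. Let $J$ now be the angular derivative on a circle close to $\partial\mathbb D$. On this circle $\eta(J)=q\zeta A/(2\lambda)$ has imaginary part $-\sinh\sigma\,e^1_\theta(J)<0$. Thus $A$ has winding number zero, and so it has no zeros. The Jacobian of $\zeta\mapsto z$ equals $|A|^2/(1-|\lambda|^4)$. ∎

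Let $\mathcal N_P=[0,t)\times\overline{\mathbb D}$ be the union of the orbits through $P$. Lemma 2.1 applies to every time slice, so the projection of $\mathcal N_P$ to space-time is a local diffeomorphism for $|\zeta|<1$. For $\zeta\ne0$, integrate along orbits to define

$$S(t',\zeta)=\int_{t'}^t(\sigma-\tanh\sigma)\,dt''\ge0. \tag{2.6}$$

When no time is indicated, $S$ means $S(0,\cdot)$.

**Lemma 2.2.** *On $\mathcal N_P$,*

$$dS=\sinh\sigma\,e^2_\theta-\sigma\,dt'. \tag{2.7}$$

*On the disc $\Psi_P$ one has $dS=\tanh\sigma\operatorname{Re}\eta$. The function $S$ vanishes on $\partial\mathbb D$ and has no critical point in $\mathbb D\setminus\{0\}$. Moreover, $\oint\alpha=2\pi t$ on positively oriented circles around $0$.*

*Proof.* Since $\Omega$ vanishes over $P$ and $\iota_X\Omega=0$, the form $\alpha$ is closed on $\mathcal N_P$. Its period over $P$ is $2\pi t$. The right side of (2.7) is the closed form $\operatorname{Im}\alpha-d(t'\sigma)$. It vanishes on the fibre over $P$ and takes the value $\tanh\sigma-\sigma$ on $X$. This proves (2.7). There are no critical points because $A\neq0$. ∎

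## 3. Uniform estimates on the discs

From now on the data are nontrapping and $T/2\le t<T<\infty$. By finite propagation speed, there is $L$ such that $\varphi$ is constant on the whole past of $P$ when $|z|\ge L$. It suffices to treat $|z|\le L+1$. Constants are independent of $P$ unless indicated.

### 3.1. Length and energy

**Lemma 3.1.** *The length of $\Gamma_P$ and the integral $\int_{\mathbb D}\|d\Psi_P\|^2$ are uniformly bounded. All the discs project into one compact set.*

*Proof.* For bounded sets $E$ of finite perimeter, consider the functional used by Taimanov [20],

$$\mathcal A(E)=\operatorname{Per}(E)+\int_E\tfrac12\rho_t(0,z)\,dx\,dy,$$

where the perimeter is measured in $e^{\varphi_0}|dz|^2$. We claim that

$$h:=\sup_E\Big(-\int_E\tfrac12\rho_t\Big)\Big/\operatorname{Per}(E)<1 .$$

Intersecting with a large ball does not increase the perimeter, so we may work inside that ball. Suppose $h\ge1$. A maximizing sequence has bounded perimeter, and its area is bounded below by the isoperimetric inequality. So $h$ is attained, and consequently $\mathcal A$ has a nonempty minimizer. Planar minimizers have smooth boundary [15, Part III], on which $\kappa+b=0$. This is a closed magnetic geodesic, contrary to nontrapping.

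By Lemma 2.1, the winding number $W$ of $\Gamma_P$ is nonnegative. Apply the definition of $h$ to the sets $\{W\ge j\}$ and use the coarea formula. With Lemma 2.2 this gives

$$2\pi t=\operatorname{length}(\Gamma_P)+\int\tfrac12\rho_tW\,dx\,dy\ge(1-h)\operatorname{length}(\Gamma_P).$$

The open map $\zeta\mapsto z$ takes values in the convex hull of $\Gamma_P$, which proves the last assertion. Also $\int|A|^2\le\int dx\wedge dy\le C$ by Stokes' theorem.

To bound $B$, use the smooth form $\psi=|\lambda|^2\operatorname{Re}\vartheta$. We have $d\sigma=\operatorname{Im}\vartheta-b\tanh\sigma\operatorname{Re}\eta$. Together with (2.3), this gives

$$d\psi=\big(2|B|^2+O(|A||B|)\big)\,d\mathrm{Area}_\zeta+O(1)\,dx\wedge dy .$$

Since $\oint_{\partial\mathbb D}\psi=\oint(\kappa+b)\,ds\le C$, we obtain $\int|B|^2\le C$. ∎

### 3.2. Coordinates near $|\lambda|=1$

Call a smooth function *flat* if it vanishes to infinite order at $\sigma=0$.

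Take a point of $\{|\lambda|=1\}$ over the compact set of Lemma 3.1. Choose a segment of its magnetic geodesic with both ends outside that set. A thin flow box around the segment has coordinates $(s,I_1,I_2)$, where $s$ is arclength along the flow, the $I_j$ are first integrals, and $\Omega=dI_1\wedge dI_2$.

Here $\eta=\partial_\theta I_1\,dI_2-\partial_\theta I_2\,dI_1$, so the components of $\partial_\theta I$ are independent Jacobi fields. Hence:

> The vector $\partial_\theta I\in\mathbb R^2$ turns with nonzero angular speed as $s$ increases. It turns by $\pi$ between consecutive conjugate points. (3.1)

By Borel's lemma, extend $I$ to a smooth $\mathbb C^2$-valued function $f(z,\theta+i\sigma)$ with Taylor series $\sum_j(i\sigma)^j\partial_\theta^jI/j!$. We call the flow box, thickened by small $\sigma\ge0$, a *tube*. On a tube,

$$\operatorname{Im}f=\sigma\big(\partial_\theta I+O(\sigma^2)\big),\qquad \partial_wf=\sigma^{-1}\operatorname{Im}f+O(\sigma). \tag{3.2}$$

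Up to flat errors, $df_1,df_2$ span the same space as $\eta,\vartheta$, and $\Omega=df_1\wedge df_2$.

The forms $dz,dw$ are combinations of $\eta,\vartheta$ and their conjugates, with coefficients of the form (smooth)$/\sigma$. So on any part of a disc lying in a tube,

$$|df|\asymp\|d\Psi\|,\qquad |dz|+|dw|\le C|df|/\sigma,\qquad \bar\partial f=\mathcal Q(z,w)\,\overline{\partial f}, \tag{3.3}$$

where $\mathcal Q$ is a flat matrix. On $\partial\mathbb D$ the function $f$ is real.

A bound on $\|d\Psi\|$ now implies local bounds on all derivatives of $f$, up to $\partial\mathbb D$. Indeed, by (3.3), each derivative of a flat function along the disc is another flat function times $df$. So the Schauder estimates can be iterated.

Also $|d|\lambda|^2|\le C\|d\Psi\|$, and a disc cannot leave a tube through its ends. Hence, if $\|d\Psi_n\|\le C$, a subsequence converges in the following sense. Near each point, either $(z,\lambda)$ converges in $C^\infty$ with $|\lambda|<1$, or the maps stay in one tube and $f$ converges in $C^\infty$.

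We call the result a *limit disc*. Its function $|\lambda|$ is continuous. In tubes it satisfies $|\bar\partial f|\le C_j|\operatorname{Im}f|^j$ for all $j$.

### 3.3. The gradient bound

**Proposition 3.2.** *One has $\|d\Psi_P\|\le C$ on $\overline{\mathbb D}$. Consequently $\mu\le C$ and $|\varphi|\le C$.*

*Proof.* Suppose not, and rescale around the maximum points of $\|d\Psi_n\|$. By Subsection 3.2 we obtain a nonconstant limit of finite energy, defined on the plane or on a half-plane.

By the length–area argument, there are radii $r_j\to\infty$ such that the circles or arcs of radius $r_j$ have $\|d\Psi\|$-length $\varepsilon_j\to0$. Let $D_j$ be the region they enclose. After passing to a subsequence, one of two cases occurs.

**Case 1: $|\lambda|\le1-c$ on these curves.** They are then full circles, and the domain is the plane. The map $z_n$ is open and has oscillation $O(\varepsilon_j)$ on $\partial D_j$. Hence $z_n$ converges locally uniformly to a constant.

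Suppose $|\lambda|=1$ at some point. There $f$ is real, and its first nonconstant Taylor term is holomorphic. So $\operatorname{Im}f$ takes nearly opposite directions nearby. By (3.1) and (3.2), $z_n$ then varies by a fixed amount, a contradiction.

Thus $|\lambda|<1$ everywhere. So $\lambda$ is a bounded entire function, and the limit is constant.

**Case 2: $|\lambda|\to1$ on these curves.** For large $j$ and $n$, the region $D_j$ does not contain the centre of the original disc. This is clear when $D_j$ meets the boundary. Otherwise, $\partial D_j$ is mapped into a tube, which is simply connected. So $\lambda_n$ has winding number zero on $\partial D_j$.

By Lemma 2.2, the oscillation of $S_n$ on $D_j$ is at most its oscillation on $\partial D_j$, which is $O(\varepsilon_j)$. Therefore $dz=0$ in the limit wherever $|\lambda|<1$, and $\lambda$ is holomorphic there. By Hurwitz's theorem it has no zero.

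Thus $\sigma=-\log|\lambda|$ is nonnegative and harmonic where positive, hence subharmonic. It tends to zero on $\partial D_j$, so $\sigma\equiv0$. Then $f$ is real and holomorphic, and the limit is again constant.

This proves the gradient bound. It gives $\mu\le C$ by (2.5) and $\varphi\ge-C$ by (2.4).

Near $\zeta=0$, the formulas for $\hat\eta$ and $\hat\vartheta$ give $|\bar\partial\lambda|\le C|\lambda|$. In a limit disc, $\lambda$ cannot vanish identically near $0$, by unique continuation and because $|\lambda|=1$ on $\partial\mathbb D$. By Hurwitz's theorem its zero at $0$ is simple. So (2.4) gives $\varphi\le C$. ∎

By unique continuation, a limit disc is nowhere locally constant. Hence its *contact set*

$$\mathcal Z=\{\zeta\in\overline{\mathbb D}:\sigma(\zeta)=0\}$$

has empty interior, and the limit is determined by its restriction to the complement of $\mathcal Z$. The discs and their limits therefore form a compact metrizable space. One may use the uniform distance between the functions $\big(t,(1-|\lambda|^2)z,(1-|\lambda|^2)\lambda,|\lambda|^2\big)$.

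The functions $S$ converge locally uniformly on $\overline{\mathbb D}\setminus\{0\}$. Finally, no limit is constant on a boundary arc, so

$$\int_{\omega_0}^{\omega_0+1}\mu(P,\omega)\,d\omega\ge c\qquad\text{for all }P,\ \omega_0. \tag{3.4}$$

## 4. Analysis of the branch points

Fix a limit of discs $\Psi_{P_n}$ with $P_n=(t_n,z_n)\to(T,z_*)$. A *branch point* is a zero of its differential, taken in the coordinates of Subsection 3.2. The set $\mathcal Z$ may contain interior points of $\mathbb D$, so we study it first.

### 4.1. The contact set

**Lemma 4.1.** *$S=0$ on $\mathcal Z$.*

*Proof.* By Proposition 3.2, $q_-\le q\le q_+$ for positive constants $q_\pm$.

*Step 1: an upper bound for $S$.* On $\mathcal N_P$, let $\tau=t-t'$ and let $r$ be the Euclidean distance to the vertical line through $P$. We claim that

$$S\le\bar S:=2\tau\log\Big(1+\frac{4T}{q_-r}\Big). \tag{4.1}$$

By (2.7), in local space-time coordinates $S$ solves $\partial_\tau S=\operatorname{arcsinh}(|\nabla S|/q)$. Since $|\nabla\bar S|\le2T/r$, we have $\partial_\tau\bar S>\operatorname{arcsinh}(|\nabla\bar S|/q)$.

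Near $\zeta=0$ we have $S\le\tau(C_P-\log|\zeta|)$ and $r\le C_P|\zeta|$, so $S<\bar S$ there. Away from $\zeta=0$, the function $S$ vanishes at $\tau=0$ and at $|\zeta|=1$. At a positive maximum of $S-\bar S$ we would have $\nabla S=\nabla\bar S$ and $\partial_\tau S\ge\partial_\tau\bar S$. This is impossible, which proves (4.1).

*Step 2: a light ray on $[t_1,t_2]\subset[0,T)$ has spatial diameter at least $(t_2-t_1)/q_+$.* Let $P'$ be its endpoint. Consider a past-directed curve with $q|\dot z|\le v<1$, lifted to $\mathcal N_{P'}$. Along it, $dS/d\tau\ge\sigma-v\sinh\sigma$, which is positive for small $\sigma>0$. So the lift never reaches $|\zeta|=1$ and can be continued.

Lifting straight segments from $P'$, we lift every closed Euclidean disc of radius less than $(t_2-t_1)/q_+$, centred below $P'$, into the interior of the slice $t_1$.

Now take a timelike orbit with label $\zeta$, and lift the vertical segments from its points down to time $t_1$. This gives a path from $0$ to $\zeta$ in that slice, lying over the spatial track of the orbit. For $|\zeta|$ close to $1$, the track must therefore leave the chosen disc. Letting $|\zeta|\to1$ proves the claim.

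*Step 3.* Let $\zeta\in\mathcal Z$. Along a subsequence, the orbits labelled by $\zeta$ converge on compact subsets of $[0,T)$ to a light ray. By Step 2, for small $\delta$ there is $t'\in[T-2\delta,T-\delta]$ at which this ray has distance at least $c\delta$ from $z_*$. On $[0,t']$ we have $\sigma_n\to0$. So (2.6) and (4.1) give $S(\zeta)\le C\delta\log(1/\delta)$. Let $\delta\to0$. ∎

**Lemma 4.2.** *The set $\overline{\mathbb D}\setminus\mathcal Z$ is connected and contains no branch point. The only Jordan curve in $\mathcal Z$ is $\partial\mathbb D$.*

*Proof.* Consider a component of $\overline{\mathbb D}\setminus\mathcal Z$ that does not contain $0$. On it $S\equiv0$, by Lemma 4.1 and the maximum principle for $S_n$. So $z$ is constant and $\sigma$ is harmonic there. Since $\sigma$ is positive with zero boundary values, this is impossible. This proves connectedness. The last assertion follows because $\mathcal Z$ has empty interior.

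By Lemma 2.1 and Hurwitz's theorem, $A$ either has no zero on $\overline{\mathbb D}\setminus\mathcal Z$ or vanishes identically. The second alternative contradicts $\oint\alpha=2\pi T$. ∎

### 4.2. Location of the branch points

**Lemma 4.3.** *There is no branch point in $\mathbb D$. Suppose $f-f(\zeta_0)$ vanishes to order $m$ at $\zeta_0\in\partial\mathbb D$. Then, for small $r$ and large $n$, the vector $\partial_\theta I$ turns by $(m-1)\pi+O(r)$ along the arc of $\Gamma_{P_n}$ corresponding to $|\zeta-\zeta_0|\le r$.*

*Proof.* Let $\zeta_0\in\mathcal Z$. Choose a local holomorphic coordinate $\xi$ centred at $\zeta_0$, real on the boundary if $\zeta_0\in\partial\mathbb D$. Normalize $f(\zeta_0)=0$. The Taylor series of $f$ is holomorphic and nonzero, say $f=p\,\xi^m+O(|\xi|^{m+1})$.

At a boundary point, $p$ is real. At an interior point, $p$ is a complex multiple of a real vector. Otherwise $\operatorname{Im}f$ would wind around $0$ on small circles, whereas the approximants $\operatorname{Im}f^n$ have no zero in $\mathbb D$. After a linear change of $I$ with determinant one,

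$$f_1=p_1\xi^m+O(|\xi|^{m+1}),\qquad f_2=O(|\xi|^{m+1}),\qquad p_1\ne0. \tag{4.2}$$

Near $\zeta_0$, the set $\{\operatorname{Im}f_1=0\}\cap\mathbb D$ consists of arcs issuing from $\zeta_0$, which we call *arms*. There are $2m$ arms at an interior point and $m-1$ at a boundary point. Along each arm $|f_1|$ increases. Locally, $\mathcal Z$ is contained in the union of the arms and $\partial\mathbb D$. In particular, it is contained in finitely many arcs.

Each compact piece of an arm is approximated by an arc of $\{\operatorname{Im}f_1^n=0\}$. On that arc $|\operatorname{Im}f_2^n|\asymp\sigma_n>0$. Up to a flat error, $\eta=\partial_wf_1\,df_2-\partial_wf_2\,df_1$. So (3.2) and Lemma 2.2 give, along the arc,

$$dS_n=-\big(1+O(\sigma_n)\big)\operatorname{Im}f_2^n\;df_1^n. \tag{4.3}$$

Pass to a subsequence on which the sign of $f_1^n\operatorname{Im}f_2^n$ is fixed on each arm. Call the arm *descending* if this sign is positive. On such an arm $S$ is nonincreasing, by (4.3). Since $S(\zeta_0)=0$ and $S\ge0$, both $S$ and $\operatorname{Im}f_2$ vanish on it. Hence **every descending arm lies in $\mathcal Z$.**

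When an arm is crossed counterclockwise, $\operatorname{Im}f^n$ turns by approximately $-\pi$ if the arm is descending, and by approximately $+\pi$ otherwise. At an interior point the total turning is zero. So exactly $m$ of the $2m$ arms are descending.

By (3.1), the coordinate $s$ jumps across an arc of $\mathcal Z$, and the sign of this jump determines the descending direction. That direction is therefore independent of the tube and constant along the arc.

Now follow a descending arm. At every interior point reached, we can continue along a descending arm of that point, and this arm differs from the one by which we arrived. By Lemma 4.2 the path never meets itself. Since $\mathcal Z$ lies in finitely many arcs, a maximal such path ends on $\partial\mathbb D$.

A descending arm at a boundary point would thus produce a Jordan curve in $\mathcal Z$ other than $\partial\mathbb D$. So would two descending arms at an interior point. Therefore $m=1$ at interior points.

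At a boundary point no arm descends. Hence $\operatorname{Im}f^n$ turns by $(m-1)\pi+O(r)$ along a half-circle of radius $r$. By (3.2), $\sigma^{-1}\operatorname{Im}f^n$ extends to the closed half-disc without zeros, and it equals $\partial_\theta I$ on $\partial\mathbb D$. The second assertion follows. ∎

### 4.3. Order of the branch points

**Proposition 4.4.** *A limit disc has finitely many branch points. All of them lie on $\partial\mathbb D$, and $m=2$ in (4.2) at each of them.*

*Proof.* By (4.2) the branch points are isolated. It remains to exclude $m\ge3$.

Suppose $m\ge3$. By Lemma 4.3 and (3.1), arcs of $\Gamma_{P_n}$ converge in $C^1$ to a magnetic geodesic segment $\gamma$ that has two conjugate points in its interior. In normal coordinates along $\gamma$, write such an arc of $\Gamma_P$ as a graph at distance $v(s)$ to the right of $\gamma$. The bounds $0<\kappa+b\le C$ give, when $\|v\|_{C^1}$ is small,

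$$|v''|\le C,\qquad v''+Kv\le C(v^2+v'^2),\qquad \int_{\rm arc}(\kappa+b)\,ds\le C\|v\|_{C^1}. \tag{4.4}$$

Fix a small $\delta>0$. As long as $\|v\|_{C^1}\le\delta$, the arc corresponds to an $\omega$-interval of length less than $1$, by (2.5), (3.4) and (4.4).

Starting from $P_n$, move $P$ with unit speed in the slice $t=t_n$, opposite to the ray direction at the first endpoint of this interval. This is possible because the solution is smooth on the whole slice. By Lemma 2.1 and $\mu\le C$, the function $v$ increases everywhere at a rate at least $c$. So $\|v\|_{C^1}$ reaches $\delta$ after a displacement $O(\delta)$, and at that moment $v\ge-o(1)$.

Letting $n\to\infty$, we obtain $v\in C^{1,1}$ with

$$v\ge0,\qquad \|v\|_{C^1}=\delta,\qquad v''+Kv\le C\delta\,(v+|v'|).$$

By the strong maximum principle, $v>0$ in the interior of $\gamma$. So $u=v'/v$ is finite there and satisfies $u'+u^2+K\le C\delta(1+|u|)$. For small $\delta$ this contradicts Sturm comparison between the two conjugate points. ∎

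## 5. Proof of the main theorem

### 5.1. Finite-dimensional description near a limit disc

Fix a limit disc $\Psi_*$ with branch points $e^{i\omega_1^*},\dots,e^{i\omega_k^*}$. At each of them use coordinates as in (4.2), and let primes denote $\partial_\omega$ on the boundary. Replacing $I$ by $-I$ if necessary, we may assume $f_1''(\omega_j^*)>0$.

Let $\mathcal O$ be the open set of those $P$ for which $\Psi_P$ is sufficiently close to $\Psi_*$. For $P\in\mathcal O$, the function $f_1$ has a unique critical point $\omega_j$ near $\omega_j^*$. Set

$$R_j=f_1(\omega_j),\qquad \nu_j=f_2'(\omega_j).$$

On the boundary $|f'|\asymp\mu$, so $|\nu_j|\asymp\mu(P,\omega_j)$. Apply (4.3) on the arc of $\{\operatorname{Im}f_1=0\}$ that enters the disc at $\omega_j$. There $f_1$ decreases and $S>0$, so $\nu_j>0$.

Since the flow preserves $\Omega$, a variation $\delta P$ satisfies

$$f_1'\,\delta f_2-f_2'\,\delta f_1=\eta_{P,\omega}(\delta P).$$

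At $\omega=\omega_j$ this is the second identity in (1.4).

**Lemma 5.1.** *Given $N$, if $\mathcal O$ is small enough, then $\varphi,\omega_j,\nu_j$ are $C^N$ functions of $(t,z,R)$, defined near the limiting value of $(t,z,R)$. Moreover, $\partial_{R_j}\Phi\le-c$.*

*Proof.* *Step 1: a smooth system of equations.* Near each point of $\mathcal Z$, the directions of $\operatorname{Im}f$ for all discs close to $\Psi_*$ lie in a fixed angle smaller than $2\pi$. This is clear at an unbranched boundary point. In the other two cases, $\operatorname{Im}f_2$ has one sign on the single interior arc $\{\operatorname{Im}f_1=0\}$. Away from that arc, (4.2) shows that the opposite sign can occur only where $|\operatorname{Im}f_2|\ll|\operatorname{Im}f_1|$.

By (3.1) and (3.2), the corresponding part of the tube has coordinates given by $\operatorname{Re}f$ and the polar coordinates of $\operatorname{Im}f$. After a cutoff, every flat function there is a smooth function of $f$ on a full neighbourhood in $\mathbb C^2$. So (3.3) becomes a smooth elliptic system for $f$. The transition between two tubes also extends smoothly, since it differs by a flat function from an almost analytic extension of the real transition.

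Cover $\overline{\mathbb D}$ by finitely many small discs and half-discs $D_i$, each with its coordinates. On a neighbourhood of $\Psi_*$ in $\bigoplus_iH^{N+5}(D_i;\mathbb C^2)$, define a $C^N$ map $\mathcal F$ with the following components:

- the elliptic equations;
- the imaginary parts of the coordinates on $\partial\mathbb D$;
- the matching conditions on the overlaps;
- $\lambda(0)$ and $\operatorname{Im}\partial_\zeta\lambda(0)$;
- the numbers $\frac1{2\pi}\operatorname{Re}\oint\alpha$, $z(0)$ and $R_1,\dots,R_k$, where the integral is over a small circle around $0$.

For $P\in\mathcal O$ we have $\mathcal F(\Psi_P)=(0,t,z,R)$. By elliptic estimates, $D\mathcal F(\Psi_*)$ has closed range.

*Step 2: $D\mathcal F(\Psi_*)$ is injective.* Let $V$ be in its kernel. Since $V$ is an infinitesimal holomorphic deformation, $\iota_V\Omega$ restricts to a closed $(1,0)$-form on the disc. It is therefore holomorphic off $\mathcal Z\cup\{0\}$, and by continuity of its derivatives it is holomorphic on $\mathbb D\setminus\{0\}$. It is real on $\partial\mathbb D$.

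The form $\Omega$ has a double pole at $\lambda=0$, and $V(0)=0$. So $\iota_V\Omega$ has at most a simple pole at $0$. Its period is $2\pi\,\delta t=0$. Thus it is holomorphic on $\mathbb D$ and real on the boundary, and so it vanishes.

It follows that $V=d\Psi_*(Y)$ for a vector field $Y$ tangent to $\partial\mathbb D$. By Proposition 4.4, $Y$ is holomorphic except for at most simple poles at the points $e^{i\omega_j^*}$. The conditions $\delta R_j=0$ remove these poles. Since $Y(0)=0$, the field $Y$ generates a rotation. The condition on $\operatorname{Im}\partial_\zeta\lambda(0)$ then gives $Y=0$.

Closed subspaces of Hilbert spaces are complemented, so $\mathcal F$ has a local $C^N$ left inverse. Hence $\Psi_P$ is a $C^N$ function of $(t,z,R)$. So are $\omega_j$ and $\nu_j$, and so is $\varphi$ by (2.4).

*Step 3: the sign.* Take $Y=\cot\big(\frac{\omega-\omega_j^*}2\big)\partial_\omega$. Then $V=d\Psi_*(Y)$ is smooth and solves the linearized equations. It has

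$$\delta t=\delta z=0,\qquad \delta R_i=2f_1''(\omega_j^*)\,\delta_{ij}.$$

Near the centre, $Y=(\zeta+O(\zeta^2))\partial_\zeta$, so (2.4) gives $\delta\varphi=-2$. Therefore $\partial_{R_j}\Phi=-1/f_1''(\omega_j^*)<0$ at the limit point. ∎

### 5.2. Proof of Theorem 1.1

By compactness, finitely many sets $\mathcal O$ cover $\{T-\delta<t<T,\ |z|\le L\}$ for some $\delta>0$. On the remaining region all derivatives of $\varphi$ are bounded, and we take $k=0$. This proves part 3.

Let $\mu_*(P)=\min\{1,\min_\omega\mu(P,\omega)\}$. Near $\omega_j$ we have $\mu\asymp|f'|\asymp\nu_j+|\omega-\omega_j|$, and elsewhere $\mu\ge c$. So $\mu_*\asymp\min\{1,\nu_1,\dots,\nu_k\}$ on $\mathcal O$. Differentiating (1.4) gives

$$d\varphi=\sum_{j=1}^k\frac{\partial_{R_j}\Phi}{\nu_j}\Big(dt-q(-\sin\omega_j\,dx+\cos\omega_j\,dy)\Big)+O(1).$$

All the coefficients in the sum are negative. Consequently,

$$\partial_t\varphi\le C-\frac c{\mu_*},\qquad |\partial_{t,z}\varphi|\le\frac C{\mu_*}. \tag{5.1}$$

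Together with Proposition 3.2, this proves part 1.

Along any light ray, (1.3) and (5.1) give

$$\dot\mu=\tfrac12\mu\,\partial_t\varphi\le\tfrac12(C\mu-c).$$

Once $\mu\le c/(2C)$, it decreases at a rate at least $c/4$. Since $\mu$ stays positive for $t<T$, we conclude that

$$m(t):=\inf_{z,\omega}\mu\ge c'(T-t).$$

The second bound in (5.1) gives $(\log\mu)^{\displaystyle\cdot}\ge-C/m(t)$ along every ray. Hence $m'\ge-C$ almost everywhere. Since $\varphi$ is bounded and $T$ is maximal, (5.1) forces $\liminf_{t\to T}m(t)=0$. Therefore $m(t)\le C(T-t)$.

Inserting $m(t)\asymp T-t$ into (5.1) gives both gradient bounds in part 2 for $t$ near $T$. They extend to all $t<T$, because $\|\partial_{t,z}\varphi(t)\|_{L^\infty}$ is continuous and never vanishes for a nonconstant solution. This completes the proof of Theorem 1.1. ∎
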